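\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Fibers of Lipschitz quotient mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A map $f:\R^n\to\R^n$ is a Lipschitz quotient if the image of every ball $B(x,r)$ lies between two balls about $f(x)$ with radii comparable to $r$. In the plane such maps are finite-to-one, and Bates, Johnson, Lindenstrauss, Preiss and Schechtman asked whether the same holds in higher dimensions. We show that it fails for every $n\geq3$, and we determine which sets can be collapsed: a closed set lies in a fiber of a Lipschitz quotient if and only if its complement satisfies a John condition. In particular, a fiber can contain a hyperplane, or have dimension arbitrarily close to $n$.

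We also show that the multiplicity of a Lipschitz quotient is always locally integrable to some power $p>1$. No single $p>1$ works for all such maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

A map $f:\R^n\to\R^d$ is an \emph{$L$-Lipschitz quotient} if
\[
B(f(x),r/L)\subseteq f(B(x,r))\subseteq B(f(x),Lr)\qquad\text{for all }x\in\R^n,\ r>0.
\]
Our purpose is to find out how far from injective such a map can be when $d=n$.

These maps appear in Gromov's book \cite{Gromov}, and were studied systematically by Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS} as nonlinear versions of linear surjections. The winding map $re^{i\theta}\mapsto re^{2i\theta}$ shows that they can branch. In the plane nothing worse happens.

\begin{theorem}[\cite{BJLPS,JLPS}]\label{t:plane}
Every Lipschitz quotient $f:\R^2\to\R^2$ is a homeomorphism followed by a complex polynomial. In particular, its fibers are finite.
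\end{theorem}

Whether the fibers of a Lipschitz quotient $f:\R^n\to\R^n$ must be finite, or at least discrete, when $n\geq3$ was asked in \cite{BJLPS}. The question is also a basic one for quasiregular mappings. A discrete Lipschitz quotient is, up to a reflection, a map of bounded length distortion in the sense of Martio and V\"ais\"al\"a \cite{MV}; see \cite{HR,Luisto}. Conversely, a Lipschitz quotient whose Jacobian does not change sign is discrete, by Reshetnyak's theorem. So the problem is whether the two inclusions above force an orientation on $f$.

To our knowledge this has remained open in every dimension $n\geq3$. Maleva \cite{Maleva} proved that $f$ is a homeomorphism when $L$ is close to $1$. The nearest result in the other direction is due to Cs\"ornyei \cite{Csornyei}, who built a Lipschitz quotient $\R^3\to\R^2$ that is constant on a plane. Her map lowers the dimension. Open maps that are not discrete, between manifolds of the same dimension $n\geq 3$, were constructed by Wilson \cite{Wilson} and Walsh \cite{Walsh}, but without Lipschitz bounds.

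Our bound on the multiplicity uses an idea from Azzam's work on quasisymmetric maps \cite{Azzam}. He compares $f$ on a cube with an affine map $A$, and divides the error by the size of the derivative $A'$:
\[
\omega_f(Q)=\inf_{A'\neq0}\left(\frac1{|Q|}\int_Q\left(\frac{|f-A|}{|A'|\diam Q}\right)^2\right)^{1/2}.
\]
A Carleson estimate for $\omega_f$ organizes the cubes into generations of stopping-time regions. Passing from one generation to the next changes $\diam f(Q)/\diam Q$ by a bounded factor, so $f$ is bi-Lipschitz on the set of points that see boundedly many generations. This builds on work of Dorronsoro \cite{Dorronsoro}, Jones \cite{Jones}, and David and Semmes \cite{DS}.

For a Lipschitz quotient, what changes by a bounded factor at each stop is the number of preimages. This gives our first result.

\begin{theorem}\label{t:mult}
Let $f:\R^n\to\R^n$ be an $L$-Lipschitz quotient. There are $p>1$ and $C$, depending only on $n$ and $L$, such that for every dyadic cube $Q_0$,
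\[
\int_{\R^n}\#\big(Q_0\cap f^{-1}(y)\big)^{p}\,dy\leq C|Q_0|.
\]
\end{theorem}

The proof gives no control at the points that are stopped infinitely often. The construction behind our main result resembles the decomposition run backwards. We prescribe infinitely many generations of regions on which the normalized map starts from a fixed model. Each generation adds preimages, but changes the normalizing factor by exactly $1$.

\begin{definition}
The complement of a nonempty closed set $E\subseteq\R^n$ satisfies the \emph{John condition} with constant $c>0$ if for every $x\in\R^n$ there is a $1$-Lipschitz path $\gamma:[0,\infty)\to\R^n$ with $\gamma(0)=x$ and $\dist(\gamma(s),E)\geq cs$ for all $s$.
\end{definition}

\begin{theorem}\label{t:main}
Let $n\geq3$ and let $E\subseteq\R^n$ be nonempty and closed. The following are equivalent:
\begin{enumerate}
\item Some Lipschitz quotient $f:\R^n\to\R^n$ is constant on $E$.
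\item For some $1\leq d\leq n$, some Lipschitz quotient $\R^n\to\R^d$ is constant on $E$.
\item The complement of $E$ satisfies the John condition.
\end{enumerate}
The constants depend only on each other and on $n$. The map in \textup{(1)} can be chosen with positive Jacobian on one ball and negative Jacobian on another.
\end{theorem}

By Theorem \ref{t:plane}, the implication $(3)\Rightarrow(1)$ is false for $n=2$.

\begin{corollary}\label{c:main}
Let $n\geq3$, $s<n$ and $p>1$. Each of the following occurs for some Lipschitz quotient $f:\R^n\to\R^n$.
\begin{enumerate}
\item The map $f$ is constant on a hyperplane. In particular, it is neither discrete nor quasiregular.
\item Some fiber has Hausdorff dimension greater than $s$.
\item The integral in Theorem \ref{t:mult} is infinite for this $p$ and some $Q_0$.
\end{enumerate}
\end{corollary}

\subsection{Outline of proof}

Theorem \ref{t:mult} is proved in Section \ref{s:mult}. The implications in Theorem \ref{t:main} are located as follows.
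\begin{description}
\item[$(1)\Rightarrow(2)$] Take $d=n$.
\item[$(2)\Rightarrow(3)$] This is a short lifting argument, given in Section \ref{s:nec}.
\item[$(3)\Rightarrow(1)$] This is proved in Section \ref{s:suff}, using Sections \ref{s:tiles} and \ref{s:refine}.
\end{description}

The last implication starts from a piecewise linear map with folds. Such a map is not open along a fold. To repair this we insert small extra sheets that cover the missing values, and these have folds of their own. Two devices let us repeat the repair forever. First, the new sheets are arranged like a Whitney decomposition, so that none is outermost and each new fold is covered by other new sheets. Second, by moving the branch set we bring pieces of those sheets next to the fold, in a standard position. The second step needs $n\geq3$.

The topological tools are classical. We glue sheets along slits and move branch sets by isotopies, as in the theory of branched coverings \cite{BE}, and the initial map is a variant of Alexander's \cite{Alexander}. Section \ref{s:prelim} collects preliminaries, two of which are proved in the appendix.

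\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the maximum norm, $B(x,r)$ for the closed ball, and $Y^\circ$ for the interior of $Y$. Cubes have sides parallel to the axes. A cube $Q$ has side length $\ell(Q)$, and $\lambda Q$ is its concentric dilate. A \emph{homothety} is a map $z\mapsto\lambda z+b$; its \emph{ratio} is $\lambda>0$. The notation $a\lesssim b$ means $a\leq Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$.

We abbreviate piecewise linear to PL. Triangulations of open sets are locally finite, and all PL maps between $n$-dimensional sets are invertible on each $n$-simplex. A PL map $F$ is \emph{positive} on a set if its Jacobian is positive there. A point is \emph{regular} for $F$ if $F$ is a positive embedding near it. If $F$ is positive on an open set, every point of that set outside the $(n-2)$-skeleton is regular.

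A \emph{sheet} over a set $Y$ is the image of a continuous right inverse of $F$ on $Y$ whose values are regular points. If two sheets over convex sets meet, they coincide over the intersection of these sets.

\subsection{Basic facts about open maps and PL balls}

We say that $f$ is \emph{$c$-open at $x$} if
\begin{equation}\label{e:open}
B(f(x),cr)\subseteq f(B(x,r))
\end{equation}
for a sequence of radii $r$ tending to $0$.

\begin{lemma}\label{l:open}
\begin{enumerate}
\item If a continuous $f:\R^n\to\R^n$ is $c$-open at every point, then \eqref{e:open} holds for all $x$ and $r$ with $c/2$ in place of $c$.
\item If $f$ is a positive PL map near $x$ with singular values at least $c$, then \eqref{e:open} holds for all small $r$.
\end{enumerate}
\end{lemma}

The proof is in the appendix. We also use three standard facts from \cite[Chapter 3]{RS}.

\begin{enumerate}
\item[(P1)] Two orientation-preserving PL embeddings of an $n$-ball into the interior of a PL $n$-ball $Y$ differ by a PL homeomorphism of $Y$ that fixes $\partial Y$. This is the disc theorem.
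\item[(P2)] Let $e,e':G\to Y$ be PL embeddings between $n$-balls. Suppose that $e^{-1}(\partial Y)=e'^{-1}(\partial Y)$ is an $(n-1)$-ball on which $e=e'$. Then $e'=h\circ e$ for a PL homeomorphism $h$ of $Y$ that fixes $\partial Y$. Indeed, the closures of $Y\setminus e(G)$ and $Y\setminus e'(G)$ are balls by Newman's theorem, and the obvious map between their boundaries extends by coning.
\item[(P3)] Suppose that two disjoint PL $n$-balls in $\R^n$ have given $(n-1)$-balls in their boundaries, and that interior points of these are joined by a polygonal arc otherwise missing both balls. Then the two $(n-1)$-balls are the ends of a PL tube, which otherwise misses both balls and lies in any given neighborhood of the ends and the arc. Parametrizations of the ends that are compatible with the orientation extend to the tube.
\end{enumerate}

\subsection{Data of finite type}

We will make infinitely many PL choices, and need uniform constants. A \emph{cell structure} on an open set $\Omega$ is a locally finite covering by closed boxes $W\subseteq\Omega$ with disjoint interiors. Each cell has a scale $\ell(W)$, and the scales of touching cells differ by a factor of at most $4$. Let $W^k$ be the union of the cells that can be reached from $W$ in at most $k$ steps between touching cells. The main example is the family of Whitney cubes, that is, the maximal dyadic cubes with $\diam W\leq\frac1{10}\dist(W,\Omega^c)$.

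Suppose we are given a map $F:\Omega\to\R^n$ and further data, such as points, polyhedra, lengths or other maps. To \emph{normalize at $W$} is to move the center of $W$ and its image to the origin, and to divide lengths in both domain and target by $\ell(W)$. The data are \emph{of finite type} if, for every $k$, their normalized restrictions to the sets $W^k$, cells included, form a finite set. The definition also applies to a whole collection of open sets at once.

A positive quantity determined by such a restriction is bounded above and below. In particular, so are the singular values of a PL map of finite type. If we attach to each $W$ new objects in $W^k$ that take finitely many normalized values, the data remain of finite type.

\begin{lemma}\label{l:select}
Suppose that data of finite type are given, and that for each cell $W$ we must choose some objects in $W^k$. Suppose that the requirements involve only the normalized data and choices in $W^{k}$, and can be met whatever admissible choices have already been made for other cells. Then the choices can be made of finite type.
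\end{lemma}

This is also proved in the appendix. We use it for all general position choices and all applications of (P1)--(P3).

\section{A Carleson estimate bounds the multiplicity}\label{s:mult}

In this section $f$ is an $L$-Lipschitz quotient of $\R^n$, dyadic cubes are half-open, and constants depend on $n$ and $L$. Define $\Omega_f(Q)$ like $\omega_f(Q)$, but without the factor $|A'|$. Dorronsoro's theorem \cite{Dorronsoro}, applied to a cutoff of the Lipschitz map $f$, gives
\begin{equation}\label{e:dor}
\sum_{Q\subseteq Q_0}\Omega_f(5Q)^2|Q|\lesssim|Q_0|,
\end{equation}
where the sum is over dyadic cubes.

\begin{lemma}\label{l:good}
We have $\omega_f(5Q)\sim\Omega_f(5Q)$. There is $\ve_0>0$ such that if $\omega_f(5Q)<\ve_0$, $x\in Q$ and $\ell(Q)<\|x-x'\|\leq2\ell(Q)$, then $f(x)\neq f(x')$.
\end{lemma}

\begin{proof}
Let $A$ attain $\Omega_f(5Q)$. It is an orthogonal projection of $f$ in $L^2(5Q)$, so $|A'|\lesssim1$ and $f-A$ is $C$-Lipschitz. Hence, if $\Omega_f(5Q)$ is small, then $|f-A|\leq\ell(Q)/(8L)$ on $5Q$. Let $x_Q$ be the center of $Q$. For each unit vector $v$ there is $z\in B(x_Q,\ell(Q))$ with $f(z)-f(x_Q)=\ell(Q)v/L$. It follows that $|(A')^Tv|\geq1/(2L)$, so all singular values of $A'$ are at least $1/(2L)$. Thus $\omega_f(5Q)\leq2L\Omega_f(5Q)$, and $|f(x)-f(x')|\geq\ell(Q)/(4L)$ for $x,x'$ as in the statement.

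Conversely, suppose $\omega_f(5Q)$ is small and $A$ nearly attains it. The $L^2$ mean oscillation of $A$ on $5Q$ is comparable to $|A'|\ell(Q)$, and that of $f$ is $\lesssim\ell(Q)$. So $|A'|\lesssim1$ and $\Omega_f(5Q)\lesssim\omega_f(5Q)$. Since always $\omega_f\leq1$ and $\Omega_f\leq L$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mult}]
Call $Q$ \emph{bad} if $\omega_f(5Q)\geq\ve_0$, and let $b(x)$ count the bad cubes $Q\subseteq Q_0$ containing $x$. By \eqref{e:dor} and Lemma \ref{l:good}, the bad cubes inside any dyadic cube $R$ have total measure $\lesssim|R|$. The John--Nirenberg iteration (see \cite[Section IV.1]{DS}) gives $\beta>0$ with
\begin{equation}\label{e:JN}
\int_{Q_0}e^{\beta b}\lesssim|Q_0|.
\end{equation}

Let $Z$ be a nonempty finite subset of $Q_0\cap f^{-1}(y)$. Put $\ell_j=2^{-j}\ell(Q_0)$, and for $x\in Z$ let
\[
\phi_j(x)=\#\{x'\in Z:\|x-x'\|\leq\ell_j\}.
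\]
Then $\phi_0(x)=\#Z$, and $\phi_j(x)=1$ for large $j$. Therefore
\[
\#Z\log\#Z=\sum_{j\geq1}\sum_{x\in Z}\log\frac{\phi_{j-1}(x)}{\phi_j(x)}
\leq\sum_{j\geq1}\sum_{x'\in Z}\ \sum_{\substack{x\in Z\\ \ell_j<\|x-x'\|\leq2\ell_j}}\frac1{\phi_j(x)}.
\]
By Lemma \ref{l:good}, the innermost sum is empty unless the dyadic cube of side $\ell_j$ containing $x'$ is bad. Its points lie in at most $5^n$ dyadic cubes of that side, and each cube contributes at most $1$. So $\log\#Z$ is at most $5^n$ times the average of $b$ over $Z$.

Take $p=1+5^{-n}\beta$. Jensen's inequality gives $(\#Z)^p\leq\sum_{x\in Z}e^{\beta b(x)}$. Take the supremum over $Z$ and integrate in $y$. By the area formula the result is at most $L^n\int_{Q_0}e^{\beta b}$, and \eqref{e:JN} finishes the proof.
\end{proof}

\section{Caps with many partners extend to tiles}\label{s:tiles}

From now on $n\geq3$.

\subsection{Caps, ears and tiles}

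Write points as $(x,t)\in\R^{n-1}\times\R$. Let $w:\R^n\to\R^n$ be the following PL winding map about the axis $\{x_1=0,\ t=2\}$. In the $(x_1,t)$-plane, centered at $(0,2)$, it takes the eight sectors of angle $\pi/4$ in order onto the quadrants, going around twice, by rational linear maps. It preserves the other coordinates. Over $\{t<2\}$ it has two inverse branches $w_1$ and $w_2$. Set
\begin{align*}
G&=[-1,1]^{n-1}\times[0,3],& V&=[-30,30]^{n-1}\times[-30,0],& X&=w^{-1}(G)\cup w_2(V),\\
G^*&=[-2,2]^{n-1}\times[0,4],& V^*&=[-31,31]^{n-1}\times[-31,1],& X^*&=w^{-1}(G^*)\cup w_2(V^*).
\end{align*}
Let $G_0=G\cap\{t=0\}$. The sets $X\subseteq X^*$ are PL balls, since they are obtained by gluing balls along boundary discs, and $X\cap\partial X^*=w_1(G_0)$.

Fix a PL homeomorphism $\theta:G\to X$ that equals $w_1$ on $G_0$. All these polyhedra are rational, so after moving vertices slightly we may assume that $\theta$ is simplicial for rational triangulations. The \emph{ear map}
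\[
\eta=w\circ\theta:G\to G\cup V
\]
is positive and is the identity on $G_0$.

For an integer $N\geq1$ put $a=20N$, $I_N=[-a,a]^n$ and $S_N=[-a-1,a+1]^n$. Let $\rho$ be the identity on $I_N$. For $\|z\|=a+s$ with $0\leq s\leq a/4$, define its coordinates by
\[
\rho(z)_l=\sgn(z_l)\min\left\{|z_l|,\ \tfrac12(|z_l|+a-3s)\right\}.
\]
This PL map takes $\{\|z\|=a+s\}$ homeomorphically onto $\{\|z\|=a-s\}$. It is the reflection in a facet wherever the other coordinates are at most $a-3s$ in modulus. Let $\iota$ be the reflection in $\{z_1=0\}$. Then $\iota\circ\rho$ folds along $\partial I_N$ and is positive outside $I_N$.

Divide each facet of $I_N$ into $(n-1)$-cubes of side $40$, and call their centers \emph{sites}. For each site $q$, choose an orientation-preserving isometry $\Phi_q$ of the integer lattice which takes $(0,-1)$ to $q$ and the $t$-direction to the outer normal. On $[-2,2]^{n-1}\times[-1,4]$, the map $\iota\circ\rho\circ\Phi_q$ agrees with an orientation-preserving isometry $\Psi_q$. Define
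\[
T_N=S_N\cup\bigcup_q\Phi_q(G),\qquad
g_N=\begin{cases}\iota\circ\rho&\text{on }S_N,\\ \Psi_q\circ\eta\circ\Phi_q^{-1}&\text{on }\Phi_q(G).\end{cases}
\]
The sets $\Phi_q(G)$ are the \emph{ears}. In the target coordinates given by $\Psi_q$, the fold lies at $t=-1$, so the image of an ear reaches well past the fold.

Finally, given $H\geq1$, stretch the outside of $I_N$ by
\[
\sigma(z)_l=z_l+(H-1)\sgn(z_l)\max\{|z_l|-a,0\}.
\]
Put $\hat T_N=\sigma(T_N)$ and $\hat g_N=g_N\circ\sigma^{-1}$. The value of $H$ will be fixed in Section \ref{s:refine}.

\begin{definition}
Let $F$ be a map, and let $\Phi,\Psi$ be homotheties with ratios $\mu,u$.
\begin{enumerate}
\item The cube $\Phi(I_N)$ is a \emph{cap} of $F$ if $F\circ\Phi\circ\sigma=\Psi\circ\iota\circ\rho$ near $I_N$.
\item The set $\Phi(\hat T_N)$ is a \emph{tile} of $F$ if $F\circ\Phi=\Psi\circ\hat g_N$ on $\hat T_N$. Its \emph{core} is $\Phi(I_N)$.
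\end{enumerate}
In both cases $N$ is the \emph{order}, $\mu$ the \emph{mesh}, and $u$ the \emph{unit}.
\end{definition}

The formulas for $\rho$ and $\sigma$ are homogeneous in $(z,a)$. So for every integer $m\geq1$, a cap of order $N$ is also a cap of order $mN$, with mesh and unit divided by $m$.

\subsection{Partners}

A point is a \emph{simple branch point} of $F$ if, near it, $F$ agrees with $w$ near a point of the axis, after a positive PL change of coordinates in the domain and an orientation-preserving similarity in the target.

\begin{definition}
Let $x$ lie on the boundary of a cap. A regular point $x'$ is a \emph{partner} of $x$ if there are paths $\gamma,\gamma'$ on $[0,1]$ such that
\begin{enumerate}
\item $F\circ\gamma=F\circ\gamma'$, $\gamma(0)=x$ and $\gamma'(0)=x'$;
\item $\gamma(s)$ and $\gamma'(s)$ are distinct regular points for $0<s<1$;
\item $\gamma(1)=\gamma'(1)$ is a simple branch point.
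\end{enumerate}
The pair $(\gamma,\gamma')$ is called a \emph{link}.
\end{definition}

\begin{proposition}\label{p:ears}
For all $k,\kappa\geq1$ there is $M=M(n,k,\kappa)$, independent of $H$, with the following property. Let $\Omega$ have a cell structure, and let $F:\Omega\to\R^n$ be a PL map that is positive outside a locally finite family of disjoint caps $K_i$, with orders $N_i$ and units $u_i$. Put $D_i=F(K_i)$. Assume that these data are of finite type, and that for every cell $W$:
\begin{enumerate}
\item if $\partial K_i$ meets $W$, then $\kappa^{-1}\ell(W)\leq u_i\leq\kappa\ell(W)$;
\item if $i\neq j$ and $\partial K_i,\partial K_j$ both meet $W^{2k+3}$, then no hyperplane contains both a facet of $D_i$ and a facet of $D_j$;
\item every $x\in W\cap\partial K_i$ has $M$ distinct partners, with links in $W^k$.
\end{enumerate}
Then for every large integer $m$ there is a PL map $F'$ of finite type which equals $F$ on the caps and is positive outside them, and for which each $K_i$ is the core of a tile of order $mN_i$. These tiles are disjoint and locally finite in $\Omega$. Moreover, $|F'-F|\leq C\ell(W)$ on each $W$, with $C$ independent of $m$.
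\end{proposition}

Regard $K_i$ as a cap of order $mN_i$, with homotheties $\Phi,\Psi$. For large $m$ the identity defining the cap holds on $\{\|z\|\leq20mN_i+5\}$, and the corresponding neighborhoods of the caps are disjoint and locally finite. We call $\Phi\sigma(S_{mN_i})$ the \emph{thickened cap}.

For a site $q$ of this cap, put $\hat\Phi_q=\Phi\circ\sigma\circ\Phi_q$, and use $\Psi\circ\Psi_q$ as coordinates in the target. In these coordinates $F\circ\hat\Phi_q$ is the identity on $G^*$. We want to change $F$ so that this composition becomes $\eta$ on $G$. Let $G^+=G^*\cap\{t\geq1\}$.

\begin{definition}
A \emph{tether} for $q$ consists of a positive PL embedding $e:X^*\to\Omega$ and a positive PL map $\chi:G^*\cup V^*\to\R^n$ such that
\begin{enumerate}
\item $F\circ e=\chi\circ w$;
\item $\chi$ is the identity on $V^*$, and embeds $G^+$ onto a ball containing $G^+$;
\item $e\circ w_1=\hat\Phi_q$ on $G^*\cap\{t\leq1\}$, and $e(X^*)\supseteq\hat\Phi_q(G^*)$.
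\end{enumerate}
\end{definition}

\begin{lemma}\label{l:tether}
For a suitable $M(n,k,\kappa)$ and all large $m$, there is a family of tethers of finite type, one for each site, whose sets $e(X^*)$ are disjoint. Each of these sets meets the thickened caps only in $\hat\Phi_q(G^*\cap\{t=0\})$, and lies in $W^{k+1}$ for a cell $W$ containing the site.
\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{p:ears}]
Fix a site and its tether. Apply (P2) to the two embeddings of $G\cap\{t\geq1\}$ into $\chi(G^+)$ given by $\chi$ and by inclusion. We obtain a positive PL map $\chi'$ that equals $\chi$ on $V^*\cup\partial G^+$, has $\chi'(G^+)=\chi(G^+)$, and is the identity on $G\cup V$.

Next apply (P2) to the embeddings $\hat\Phi_q$ and $e\circ\theta$ of $G$ into $e(X^*)$. We obtain a PL homeomorphism $h$ of $e(X^*)$, fixing its boundary, with $h\circ\hat\Phi_q=e\circ\theta$ on $G$. On $e(X^*)$ set
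\[
F'=\chi'\circ w\circ e^{-1}\circ h.
\]
This map is positive, and has the same boundary values and the same image as $F$. On $G$ we have $F'\circ\hat\Phi_q=\chi'\circ w\circ\theta=\eta$.

Do this for every site, and let $F'=F$ elsewhere. Nothing changes on the thickened caps, so each cap has become the core of a tile. On $e(X^*)$ we have $|F'-F|\leq\diam F(W^{k+1})$, which gives the last assertion.
\end{proof}

\subsection{The proof of Lemma \ref{l:tether}}

Call a length near $W$ \emph{definite} if it is at least $c\ell(W)$, with $c>0$ independent of $m$ and $W$. The \emph{depth} of a point of $D_i$ is its distance to $\partial D_i$. Over the points of small positive depth there is a sheet adjacent to $K_i$, which we call the \emph{collar}.

\medskip
\emph{Step 1: Choices independent of $m$.} Let $x\in W\cap\partial K_i$, and consider its $M$ links. Perturb each image path $\alpha=F\circ\gamma$ so that it does not return to $F(x)$, moving its endpoint along the branch axis if necessary.

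Choose a small ball $O_x$ centered at $F(x)$ over which the partners lie in $M$ disjoint sheets, and such that the collar covers $O_x\cap D_i^\circ$ and stays away from the other caps there. We call these $M$ sheets the \emph{candidates}. Choose $s_0>0$ with $\alpha([0,s_0])\subseteq O_x^\circ$ for all $M$ links. Then choose a concentric ball $O_x'$ whose double lies in $O_x^\circ$ and misses each $\alpha([s_0,1])$.

Finitely many balls $O_x'$ cover $F(W\cap\partial K_i)$, and we keep only these. All these choices can be made of finite type and inside $W^{k+1}$. The candidates are compact sets of regular points. So they are at a definite distance from the caps and from the branch points at which our links end.

\medskip
\emph{Step 2: A private sheet for each site.} Let $\kappa_1=\kappa^24^{2k+3}$. Choose $R_1$ large depending on $n$ and $\kappa_1$, and let $R_2=10\sqrt n\,\kappa_1R_1$.

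Consider a site $q\in W\cap\partial K_i$, and put $\delta=u_i/m$. Pick one of the retained balls $O_x'\ni F(q)$. For large $m$ the ball $B_q=B(F(q),R_2\delta)$ lies in $O_x$, so the candidates give $M$ disjoint sheets over $B_q$. We want to choose one of them for each site, so that all the chosen sheets are disjoint.

A site $q'$ can compete with $q$ only if $q'\in W^{2k+3}$ and $B_{q'}$ meets $B_q$. The unit of its cap is then within a factor $\kappa_1$ of $u_i$. By hypothesis (2) and finite type, distinct parallel facets containing images of sites in $W^{2k+3}$ are a definite distance apart. So for large $m$ the images of the competitors lie on at most $n$ facets. On each facet they are $\delta/\kappa_1$-separated. Hence the number of competitors is bounded in terms of $n,k,\kappa$. Let $M$ exceed this bound.

A sheet chosen for $q'$ meets at most one of the $M$ sheets for $q$. We can therefore make the choices one site at a time. For fixed $m$ there are finitely many possibilities in each cell, so the result is of finite type.

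Call the part of the chosen sheet that lies over $G^*\cup V^*$, in the coordinates of $q$, the \emph{box} of $q$. We note that
\begin{equation}\label{e:sparse}
\text{a sheet in $W^{k+1}$ over a ball of radius $R_1\delta$ meets at most one box.}
\end{equation}
Indeed, if it meets the box of $q'$, then the ball is contained in $B_{q'}$. So the sheet is part of the one chosen for $q'$, which meets no other box.

\medskip
\emph{Step 3: Arcs that avoid the boxes.} Consider the following route in the target. Start at the center of the top face of $G^*$, which has depth $5\delta$. Go towards the center of $D_i$ for a short definite distance, staying in $O_x^\circ$. Then go straight to $\alpha(s_0)$, where $\alpha$ belongs to the chosen candidate, and follow $\alpha$.

The route has two lifts, one starting in the collar and the other in the box of $q$. They end at the same simple branch point. Stop the route once both lifts are inside a fixed small neighborhood $U$ of that point on which $F$ is a copy of $w$ over a ball. For large $m$, the set $U$ misses all boxes, all thickened caps and all sets $\hat\Phi_{q'}(G^*)$.

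Along the first segment the depth increases at rate at least $1/\sqrt n$. Consider its initial piece of length $2\sqrt nR_1\delta$. The first lift of this piece is too close to $K_i$ to meet a box. The second stays in the sheet chosen for $q$, and leaves the box of $q$ at once.

At each later point $y$ of the route, the two lifts extend to disjoint sheets over $B(y,R_1\delta)$. These sheets miss the thickened caps and all the sets $\hat\Phi_{q'}(G^*)$. On the first segment this holds because the ball has depth greater than $5\delta$. On the rest of the route it holds for large $m$, because the sheets extend over balls of definite radius.

Mark points $y_0,y_1,\dots$ along this later part, with $y_0$ the end of the initial piece, so that the intervening subpaths have diameter at most $R_1\delta/4$. By \eqref{e:sparse}, the two sheets over $B(y_j,R_1\delta)$ meet at most two boxes. Call the images of these boxes the obstacles at $y_j$. They have diameter at most $100\sqrt n\,\kappa_1\delta$, and there are none at $y_0$.

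Starting from $y_0'=y_0$, choose $y_{j+1}'\in B(y_{j+1},R_1\delta/4)$ so that
\begin{itemize}
\item $y_{j+1}'$ is at distance at least $R_1\delta/100$ from the obstacles at $y_{j+1}$;
\item the segment $[y_j',y_{j+1}']$ misses the obstacles at $y_j$.
\end{itemize}
Each obstacle at $y_j$ is seen from $y_j'$ under an angle at most $C(n)\kappa_1/R_1$. So if $R_1$ is large, the two conditions exclude less than half of the ball, and the choice is possible.

Replace the later part of the route by this polygon, and continue it inside $F(U)$ to a point of the branch axis. Here we use $n\geq3$ twice. The axis has positive dimension, so different sites can use different branch points. Also, after a small perturbation, each route is an embedded arc and the lifts belonging to different sites are disjoint. The arc for $q$ meets $G^*$ only at its starting point, by the choice of $O_x'$ and the depth of the first two segments. By Lemma \ref{l:select}, the arcs can be chosen of finite type.

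\medskip
\emph{Step 4: Thickening.} We may assume that, in the coordinates at the branch point, the arc ends with a vertical segment that reaches the axis from below. Let $\chi$ be the identity on $V^*$, and define it on $G^+$ in three parts.

On $\{1\leq t\leq\frac54\}$ it is the vertical stretch onto $G^+$. On $\{\frac32\leq t\leq4\}$ it is a small homothetic copy in the coordinates at the branch point, which takes axis to axis and $(0,2)$ to the end of the arc. On $\{\frac54\leq t\leq\frac32\}$ it parametrizes a thin tube along the rest of the arc, as in (P3).

The two lifts of the arc extend to disjoint sheets over $\chi(G^*\cap\{t\leq\frac32\})$. These join the two sheets of the copy of $w$ over the last part. Label them so that $w_1$ corresponds to the collar, and add the chosen sheet over $V^*$. This defines an embedding $e$ of $X^*$ with $F\circ e=\chi\circ w$, and $(e,\chi)$ is a tether.

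The set $e(X^*)$ lies as close as we like to the union of $\hat\Phi_q(G^*)$, the box of $q$, and the two lifted arcs. These unions are disjoint and of finite type. So sufficiently thin tethers have all the stated properties. \qed

\section{Refining a tile}\label{s:refine}

In this section we replace a tile by infinitely many finer ones, without changing the ratio of unit to mesh.

\begin{proposition}\label{p:refine}
There are $H,C_*,L_*\geq1$, depending only on $n$, and for each $N$ a continuous map $g_N^*:\hat T_N\to\R^n$, such that the following hold.
\begin{enumerate}
\item We have $g_N^*=\hat g_N$ on $I_N$, and
\[
|g_N^*(z)-\hat g_N(z)|\leq C_*\min\{1,\dist(z,\partial\hat T_N)\}.
\]
\item On $\hat T_N^\circ$ the map $g_N^*$ is PL, with singular values in $[1/L_*,L_*]$. It has a locally finite family of disjoint tiles there, and is positive outside their cores. One of the cores is $I_N$. For each of these tiles, the mesh equals the unit and is at most $\frac12$.
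\item For every $z\in\hat T_N^\circ$ there is a point $z'$ in one of the cores with $g_N^*(z')=\hat g_N(z)$ and $|z-z'|\leq L_*\dist(z,\partial\hat T_N)$.
\item If $z$ lies in one of these tiles, of mesh $\mu$, but not in the interior of its core, then some core $K\subseteq B(z,L_*\mu)$ satisfies
\[
g_N^*(K)\supseteq B\big(g_N^*(z),(2C_*+1)\mu\big).
\]
\end{enumerate}
\end{proposition}

\subsection{Pillows}\label{s:pillow}

The \emph{pillow} over a cube $D$ is the PL sphere made of two copies $D^+,D^-$ of $D$ glued along their boundaries. We orient it so that its projection to $D$ is positive on $D^+$.

Let $F$ be positive on a cube $3K$ and affine near an interior point $a$, with $F(a)\in D^\circ$. Let $\Sigma$ be a tiny $(n-1)$-cube centered at $F(a)$, called the \emph{slit}. Cut $D^+$ along $\Sigma$, cut $3K$ along the copy of $\Sigma$ through $a$, and glue the cuts crosswise.

The result is the connected sum of $3K$ with a sphere, so it is a PL ball. It maps to $\R^n$ by $F$ and the projection. This map is positive off $D^-$ and regular at the interior points of the slit. It has simple branch points along the open $(n-2)$-faces of the slit.

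Identify the new ball with $3K$ by a PL homeomorphism that is the identity on the boundary. The formula for a cap of order $1$ from $K$ onto $D$ lifts to an orientation-preserving embedding of a slightly larger cube into the pillow, missing the slit. By (P1) we can choose the identification so that $K$ is such a cap.

We call this operation \emph{inserting a pillow}. It changes $F$ only inside $3K$. Afterwards we continue to describe paths as running in the old domain or in $D^+$.

\subsection{Placing the pillows}

Write $g=g_N$, $Z=T_N^\circ\setminus I_N$ and $d(z)=\min\{1,\dist(z,\partial T_N)\}$. As cells of $T_N^\circ$ take the Whitney cubes, subdividing those of side greater than $1$ into unit cubes. Then $d\sim\ell(W)$ on $W$.

The pairs $(g,d)$ are of finite type for all $N$ simultaneously. Indeed, only finitely many patterns occur at unit scale. At smaller scales, a fixed rational hyperplane has only finitely many normalized positions relative to the dyadic cubes near it. In particular, the singular values of $g$ lie in $[1/L_0,L_0]$ for some $L_0=L_0(n)$. All choices below are made for all $N$ at once.

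The parameters are chosen in this order: a small $\ve=\ve(n)$; large $k,\kappa$ depending on $n$ and $\ve$; the number $M=M(n,k,\kappa)$; and later $H$ and $m$. Call two objects \emph{nearby} if they meet a common set $W^{10k}$.

By Lemma \ref{l:select}, choose points $a_i\in Z$, $i\geq1$, and cubes $D_i=g(a_i)+[-r_i,r_i]^n$, of finite type, such that:
\begin{enumerate}
\item[(a)] $\ve d(a_i)\leq r_i\leq1.1\,\ve d(a_i)$;
\item[(b)] for each $z\in Z$, the ball $B(z,\ve^2d(z))$ contains more than $M$ of the points $a_i$;
\item[(c)] nearby points $a_i,a_j$ with $i\neq j$ differ in every coordinate and have different images, and $g(a_i)$ is not in the image of any nearby $(n-1)$-simplex of the triangulation for $g$;
\item[(d)] for such $i,j$, the facets of $D_i$, $D_j$ and $D_0:=g(I_N)$ lie in distinct hyperplanes.
\end{enumerate}
Generic fine nets in the cells, with generic radii, have these properties.

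Let $K_0=I_N$ and $K_i=\sigma(a_i)+[-r_i,r_i]^n$. Thus \emph{$K_i$ and $D_i$ are congruent}. We claim that for large $H$ the cubes $3K_i$, $i\geq1$, are disjoint from each other and from $K_0$. Since
\begin{equation}\label{e:local}
\sigma^{-1}(3K_i)\subseteq a_i+[-3r_i,3r_i]^n,
\end{equation}
only nearby points $a_i,a_j$ need be considered. If $l$ is the coordinate in which $a_i$ has largest modulus, then
\[
|\sigma(a_i)_l-\sigma(a_j)_l|\geq H\min\{|a_{i,l}-a_{j,l}|,\ \|a_i\|-20N\}.
\]
By (c) and finite type, the minimum is at least a fixed multiple of $r_i+r_j$. The distance from $\sigma(a_i)$ to $K_0$ has the same lower bound. This proves the claim, and we now fix $H$.

For each $i\geq1$, insert into $\hat g_N$ a pillow over $D_i$ inside $3K_i$, with slit $\Sigma_i$ centered at $g(a_i)$. Take the slits of diameter less than $\ve^2d(a_i)$, and so small that nearby slits lie in disjoint balls missing the images of the nearby $(n-1)$-simplices. Paths can then avoid nearby slits and their preimages by short detours.

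Call the resulting map $F$, and use the boxes $\sigma(W)$, with scales $\ell(W)$, as cells of $\hat T_N^\circ$. We can take $F$ of finite type. Its caps are the $K_i$, with units $u_0=1$ and $u_i=r_i/20$. Hypotheses (1) and (2) of Proposition \ref{p:ears} follow from (a) and (d).

\subsection{Finding partners}

\begin{lemma}\label{l:partners}
Let $i\geq0$, $x\in\partial K_i$ and $y=F(x)$. There are $M$ indices $j$ for which the point of $D_j^+$ over $y$ is a partner of $x$. The links stay within $k$ cells of $x$, where $k$ depends only on $n$ and $\ve$. For these $j$,
\begin{equation}\label{e:cover}
D_j\supseteq B(y,cu_i)\qquad\text{and}\qquad K_j\subseteq B(x,Cu_i),
\end{equation}
with $c,C$ depending only on $n$.
\end{lemma}

\begin{proof}
We describe the old domain in the unstretched coordinates.

\emph{Case 1: $i\geq1$ and $\dist(a_i,I_N)\geq\frac1{10}$.} Let $v$ be the midpoint of $[g(a_i),y]$, moved very slightly so that $[g(a_i),v]$ misses the image of the $(n-2)$-skeleton. This segment lifts under $g$ to a path starting at $a_i$, of length at most $L_0\sqrt n\,r_i$. The path stays in $Z$ because $\ve$ is small. Let $z$ be its endpoint.

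Let $a_j\in B(z,\ve^2d(z))$ with $j\neq i$. For small $\ve$ we have $r_j\geq0.8r_i$ and $|g(a_j)-v|\leq r_i/100$. So $D_j^\circ$ contains the $r_i/4$-neighborhood of $[g(a_i),y]$.

Let $\gamma$ run from $x$ straight through $D_i^+$ to $\Sigma_i$, cross into the old domain, follow the lifted segment, and end on an open $(n-2)$-face of the cut at $a_j$. By short detours it avoids the singular points, the other cuts, and all earlier preimages of $\Sigma_j$. Its image lies in $D_j^\circ$. Let $\gamma'$ be the copy of that image in $D_j^+$. Then $(\gamma,\gamma')$ is a link.

\emph{Case 2: $i=0$, or $\dist(a_i,I_N)<\frac1{10}$.} There is a site $q$ near $x$ such that, in the coordinates given by $\Psi_q$, the point $y$ (if $i=0$) or $g(a_i)$ (if $i\geq1$) lies in $[-20,20]^{n-1}\times[-1,-0.9]$. The convex set
\[
\Gamma=D_0^\circ\cap\big((-25,25)^{n-1}\times(-1,0)\big)
\]
is covered by a sheet of $g$ in $S_N\setminus I_N$. If $i\geq1$, choose $q$ so that this sheet contains $a_i$; note that then $D_i\subseteq V^\circ$. The ear at $q$ contains a second sheet of $g$, over all of $V^\circ$.

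Let $v$ be the point at distance $\ve^{3/2}$ from $y$ in the direction of the center of $D_i$. Let $z$ be the point over $v$ in the second sheet, so that $d(z)\sim1$. Let $a_j\in B(z,\ve^2d(z))$. Then $r_j\sim\ve$, and $\Sigma_j$ is within $C\ve^2$ of $v$. So for small $\ve$, the cube $D_j$ contains $B(y,r_j/2)$, and $\Sigma_j\subseteq D_i^\circ$. If $i=0$, then also $\Sigma_j\subseteq\Gamma$.

Draw a path in the target as follows, avoiding all other nearby slits. Lift it starting from $x$, and also from the point of $D_j^+$ over $y$.
\begin{itemize}
\item Go from $y$ across $\Sigma_j$, inside $D_i^\circ\cap D_j^\circ$. The second lift is now in the sheet over $V^\circ$.
\item If $i\geq1$, continue inside $D_i^\circ$ across $\Sigma_i$. In either case the first lift is now in the sheet over $\Gamma$ that lies in $S_N$.
\item Continue inside $\Gamma$ to $(0,-\frac12)$, and then upwards to $(0,2)$.
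\end{itemize}
The two lifts enter $w^{-1}(G)$ through $w_1(G_0)$ and $w_2(G_0)$, and meet on the axis. So they form a link.

In both cases (b) supplies $M$ indices $j$. In the old domain the links stay in a region where $d$ is comparable to its value at $\sigma^{-1}(x)$, and whose diameter is at most a constant times that value. Together with \eqref{e:local}, this bounds $k$ independently of $M$ and $H$. The inclusions \eqref{e:cover} follow from the construction.
\end{proof}

\subsection{The proof of Proposition \ref{p:refine}}

Apply Proposition \ref{p:ears} to $F$. Let $g_N^*=F'$ in the interior of $\hat T_N$, and $g_N^*=\hat g_N$ on its boundary. On each cell, both $|F-\hat g_N|$ and $|F'-F|$ are $\lesssim\ell(W)$. This gives continuity, and it gives (1) with $C_*$ \emph{independent of $m$}. Since $K_i$ and $D_i$ are congruent, the tile about $K_i$ has mesh and unit $u_i/m$. So (2) holds.

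For (3), take $z'=z$ if $z\in I_N$. Otherwise $z=\sigma(\zeta)$ with $\zeta\in Z$. Choose $a_j\in B(\zeta,\ve^2d(\zeta))$. Then $g(\zeta)\in D_j=g_N^*(K_j)$, and all of $K_j$ lies within distance $Cd(\zeta)\leq C\dist(z,\partial\hat T_N)$ of $z$.

For (4), suppose $z$ lies in the tile about $K_i$, and let $x\in\partial K_i$ be closest to $z$. From the form of the model,
\[
|z-x|+|g_N^*(z)-F(x)|\leq C\mu,
\]
with $C$ independent of $m$. By \eqref{e:cover}, some $K_j\subseteq B(x,Cm\mu)$ has image containing $B(F(x),cm\mu)$. Fix $m$ so large that $cm\geq C+2C_*+1$. Finally, choose $L_*$ large enough for (2), (3) and (4). \qed

\subsection{Passing to the limit}

\begin{lemma}\label{l:limit}
Let $f_1:\Omega\to\R^n$ be PL with singular values in $[1/\lambda,\lambda]$. Suppose that it has a locally finite family of disjoint tiles and is positive outside their cores. Then there is $f:\Omega\to\R^n$ such that:
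\begin{enumerate}
\item $f=f_1$ on the cores and outside the tiles, and $|f-f_1|\leq2C_*u$ on a tile of unit $u$;
\item $f$ is locally $L$-Lipschitz and is $c$-open at every point, where $L,c$ depend only on $n,\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The given tiles form generation $1$. Obtain $f_{j+1}$ from $f_j$ by replacing $\Psi\circ\hat g_N\circ\Phi^{-1}$ with $\Psi\circ g_N^*\circ\Phi^{-1}$ on every tile of generation $j$. The tiles created in this way form generation $j+1$.

On a core the map is a similarity of ratio $u/\mu$. This ratio lies in $[1/\lambda,\lambda]$ in the first generation, and by Proposition \ref{p:refine}(2) it passes unchanged to all descendants. So $f_{j+1}$ is locally $\lambda L_*$-Lipschitz in the interior of each tile of generation $j$. It is continuous on each such tile, and equals $f_j$ off their interiors. By induction, $f_{j+1}$ is $\lambda L_*$-Lipschitz on every segment in $\Omega$: split the segment at its first and last points outside these interiors.

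Units decrease by a factor of at least $2$ in each generation. Hence $f_j$ converges locally uniformly to a locally $\lambda L_*$-Lipschitz map $f$, and
\begin{equation}\label{e:tail}
|f-f_j|\leq2C_*u\qquad\text{on a tile of generation $j$ and unit $u$.}
\end{equation}
Moreover $f=f_j$ outside the interiors of the tiles of generation $j$. A core remains a core in all later generations, so $f=f_j$ on the cores of generation $j$ as well. This proves (1).

It remains to check openness at a point $x$. This is clear if $x$ is interior to a core, so suppose that it is not.

First suppose that $x$ is interior to a tile of every generation. Let $\mu,u$ belong to its tile of generation $j\geq2$. By Proposition \ref{p:refine}(4) and \eqref{e:tail}, there is a core $K\subseteq B(x,L_*\mu)$ of generation $j$ with
\[
f(K)=f_j(K)\supseteq B(f_j(x),(2C_*+1)u)\supseteq B(f(x),\mu/\lambda).
\]
Since $\mu\to0$ as $j\to\infty$, the map $f$ is $(\lambda L_*)^{-1}$-open at $x$.

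Otherwise, let $j$ be the first generation in which $x$ is not interior to a tile. Near $x$, the map $f_j$ is positive and PL, with singular values at least $(\lambda L_*)^{-1}$. If $x$ lies in no tile of generation $j$, then $f=f_j$ near $x$ by local finiteness, and Lemma \ref{l:open}(2) applies.

The remaining possibility is that $x\in\partial T$ for a tile $T$ of generation $j$. For small $r$, the ball $B(x,r)$ meets no other tile of that generation. Let $z\in B(x,r)$. If $z\notin T^\circ$, then $f(z)=f_j(z)$. If $z\in T^\circ$, then Proposition \ref{p:refine}(3) gives $z'\in B(x,(1+L_*)r)$, in a core of generation $j+1$, with $f(z')=f_j(z)$. Thus
\[
f(B(x,(1+L_*)r))\supseteq f_j(B(x,r)),
\]
and Lemma \ref{l:open}(2) applies again.
\end{proof}

\section{The John condition characterizes subsets of fibers}

\subsection{A fiber satisfies the John condition}\label{s:nec}

Let $f:\R^n\to\R^d$ be an $L$-Lipschitz quotient with $f=0$ on $E$. Given $x$, choose a unit vector $v$ with $f(x)=|f(x)|v$. Lift equally spaced points of the ray $f(x)+sv$ one after another, interpolate linearly, and let the spacing tend to $0$. By the Arzel\`a--Ascoli theorem we obtain an $L$-Lipschitz path $\gamma$ from $x$ with $f(\gamma(s))=f(x)+sv$. Then
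\[
\dist(\gamma(s),E)\geq|f(\gamma(s))|/L\geq s/L,
\]
so the John condition holds with $c=L^{-2}$.

\subsection{Collapsing a set that satisfies the John condition}\label{s:suff}

Let $\Omega=\R^n\setminus E$, with its Whitney cubes as cells. We treat all sets $E$ with a given John constant $c$ at once, so the constants will depend only on $n$ and $c$. The origin of the target is included in the data.

\medskip
\emph{Step 1: Chains.} Along the John path from the center $x_W$ of a cell $W$, the distance to $E$ is at least
\[
\max\{cs,\ \dist(x_W,E)-s\}\gtrsim\ell(W).
\]
Within time $C\ell(W)$ the path meets a cell larger than $W$. Perturb the path slightly and stop at the first such cell $W'$. This gives a chain of boundedly many cells from $W$ to $W'$, in which consecutive cells share an $(n-1)$-dimensional piece of boundary. We have $\ell(W')\geq2\ell(W)$, and every other cell of the chain has side at most $\ell(W)$.

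Fix $k=k(n,c)$ so that the chain lies in $W^k$, and let $M=M(n,k,2)$.

\medskip
\emph{Step 2: An initial map.} Take a triangulation of $\Omega$ of finite type in which the cells are subcomplexes. For example, subdivide the faces of each cell by those of its smaller neighbors, and cone from centers in order of increasing dimension. Pass to the barycentric subdivision, and label each vertex by the dimension of the simplex whose barycenter it is.

Let $v_0,\dots,v_n$ be unit vectors spanning a simplex with $0$ in its interior. Send a vertex with label $j$ to $\ell v_j$, where $\ell$ is the least side of a cell containing the vertex. Extend affinely to a map $f_0$. It is of finite type and invertible on each $n$-simplex, and $|f_0|\leq\ell(W)$ on $W$. Its Jacobian has opposite signs on adjacent simplices, so every cell contains a negative simplex.

\medskip
\emph{Step 3: Caps.} For each negative simplex $\tau\subseteq W$, choose
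\[
D_\tau=[-R,R]^n\qquad\text{with }10\ell(W)<R<11\ell(W).
\]
Remove the interior of $f_0(\tau)$ from the copy $D_\tau^+$ in the pillow over $D_\tau$. What remains is a PL ball, and $f_0$ identifies $\partial\tau$ with its boundary. Extend this identification over $\tau$. The extension preserves orientation because $f_0$ is negative on $\tau$. Replace $f_0$ on $\tau$ by this extension followed by the projection. By (P1) we can arrange that $D_\tau^-$ corresponds to a cap of order $1$ in $\tau^\circ$. The new map is positive outside these caps.

In each cell $W$, select one negative simplex $\tau_W$. Insert $M$ pillows in disjoint small cubes in the part of $D_{\tau_W}^+$ over $\{9\ell(W)<\|y\|<10\ell(W)\}$. Take their slits disjoint, and take them over cubes $[-R,R]^n$ with $11\ell(W)<R<12\ell(W)$.

Choose the numbers $R$ distinct for caps that meet a common $W^{2k+3}$. By Lemma \ref{l:select}, the resulting map $F$ can be taken of finite type. It satisfies $\|F\|\leq12\ell(W)$ on $W$. Hypotheses (1) and (2) of Proposition \ref{p:ears} hold with $\kappa=2$.

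\medskip
\emph{Step 4: Partners.} Let $x\in W$ lie on the boundary of a cap. Consider any of the $M$ pillows inserted in $W'$, with cube $D$ and slit $\Sigma$.

Starting from $x$, go through regular points to the boundary of the simplex containing $x$. If $x$ belongs to an inserted pillow, this requires crossing its slit. Follow the chain to $\tau_{W'}$, avoiding the $(n-2)$-skeleton and staying close to the boundary in each negative simplex. Along this path
\[
\|F\|\leq\max\{12\ell(W),2\ell(W')\}\leq6\ell(W'),
\]
so its image misses $\Sigma$. Now continue in $D_{\tau_{W'}}^+$ to an open $(n-2)$-face of $\Sigma$, avoiding the other slits.

The image of the whole path lies in $D^\circ$ and meets $\Sigma$ only at its end. So the path and its copy in $D^+$ form a link in $W^k$. This verifies hypothesis (3) of Proposition \ref{p:ears}.

\medskip
\emph{Step 5: Conclusion.} Apply Proposition \ref{p:ears}, and then Lemma \ref{l:limit}. We get a locally $L$-Lipschitz map $f$ on $\Omega$ that is $c'$-open at every point and satisfies $|f|\lesssim\dist(\cdot,E)$. Set $f=0$ on $E$. Then $f$ is Lipschitz on $\R^n$.

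Let $x\in E$ and $r>0$. The John condition provides a cell $W\subseteq B(x,r)$ with $\ell(W)\gtrsim r$. This cell contains a cap of $F$, on which $f=F$, and the image of that cap contains $B(0,\ell(W))$. So \eqref{e:open} holds at $x$ with a uniform constant. By Lemma \ref{l:open}(1), $f$ is a Lipschitz quotient.

The Jacobian of $f$ is negative inside the cores, and positive on the part of $\Omega$ outside the tiles. This completes the proof of Theorem \ref{t:main}. \qed

\subsection{The proof of Corollary \ref{c:main}}

The complement of a hyperplane satisfies the John condition, which gives (1).

For the other two parts, let $0<\lambda<\frac12$. Let $E$ be the Cantor set obtained from the unit cube by repeatedly keeping the $2^n$ corner cubes of relative side $\lambda$. Its dimension $s'=n\log2/\log(1/\lambda)$ tends to $n$ as $\lambda\to\frac12$.

Enlarge each cube of generation $j$ by $(1-2\lambda)\lambda^j/3$ on every side. The enlarged cubes of one generation are disjoint, and lie in the interiors of their enlarged parents. An enlarged cube with its enlarged children removed is connected, has a shape independent of $j$, and is at distance $\gtrsim\lambda^j$ from $E$. Moving outwards through these regions, and then along a ray, verifies the John condition. So some Lipschitz quotient $f$ vanishes on $E$, which proves (2).

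If $|y|$ is at most a small multiple of $\lambda^j$, each of the $2^{nj}$ enlarged cubes of generation $j$ contains a preimage of $y$. Hence, for small $y\neq 0$,
\[
\#\big([-1,2)^n\cap f^{-1}(y)\big)\gtrsim|y|^{-s'}.
\]
This is not in $L^p$ once $s'p\geq n$. Since $[-1,2)^n$ is a finite union of dyadic cubes, (3) follows. \qed

\section{Appendix}

\subsection{The proof of Lemma \ref{l:open}}

For (1), fix $x_0$ and $y$, and let $x$ minimize the proper continuous function
\[
x\mapsto|f(x)-y|+\tfrac c2|x-x_0|.
\]
Suppose $f(x)\neq y$. Choose $r<|f(x)-y|/c$ for which \eqref{e:open} holds. Then some $x'\in B(x,r)$ satisfies $|f(x')-y|=|f(x)-y|-cr$, contradicting minimality. So $f(x)=y$. Comparing with the value at $x_0$ gives $|x-x_0|\leq2|f(x_0)-y|/c$.

For (2), write $f(x+v)=f(x)+P(v)$ for small $v$, where $P$ is positively homogeneous and linear on each of finitely many cones. Then $|P(v)|\geq c|v|$, so $P$ is proper. Its degree is the number of preimages of a generic point of its image, and so is positive. Hence $P$ is onto, and \eqref{e:open} follows. \qed

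\subsection{The proof of Lemma \ref{l:select}}

The number of cells in $W^{4k}$ is bounded. So we can color the cells with finitely many colors in such a way that cells of the same color are more than $4k$ steps apart.

Treat one color at a time, assuming that the data and all earlier choices are of finite type. The cells of the current color then present only finitely many normalized problems. Solve each problem once, and use that solution wherever the problem occurs. Cells of the same color do not interact, and the new choices take finitely many normalized values. So the data remain of finite type, and we can pass to the next color. \qed

\begin{thebibliography}{99}

\bibitem{Alexander} J. W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math. Soc. \textbf{26} (1920), 370--372.

\bibitem{Azzam} J. Azzam, \emph{Bi-Lipschitz parts of quasisymmetric mappings}, Rev. Mat. Iberoam. \textbf{32} (2016), 589--648.

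\bibitem{BJLPS} S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss and G. Schechtman, \emph{Affine approximation of Lipschitz functions and nonlinear quotients}, Geom. Funct. Anal. \textbf{9} (1999), 1092--1127.

\bibitem{BE} I. Berstein and A. L. Edmonds, \emph{On the construction of branched coverings of low-dimensional manifolds}, Trans. Amer. Math. Soc. \textbf{247} (1979), 87--124.

\bibitem{Csornyei} M. Cs\"ornyei, \emph{Can one squash the space into the plane without squashing?}, Geom. Funct. Anal. \textbf{11} (2001), 933--952.

\bibitem{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Math. Surveys Monogr. 38, Amer. Math. Soc., 1993.

\bibitem{Dorronsoro} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. \textbf{95} (1985), 21--31.

\bibitem{Gromov} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Progr. Math. 152, Birkh\"auser, 1999.

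\bibitem{HR} J. Heinonen and S. Rickman, \emph{Geometric branched covers between generalized manifolds}, Duke Math. J. \textbf{113} (2002), 465--529.

\bibitem{JLPS} W. B. Johnson, J. Lindenstrauss, D. Preiss and G. Schechtman, \emph{Uniform quotient mappings of the plane}, Michigan Math. J. \textbf{47} (2000), 15--31.

\bibitem{Jones} P. W. Jones, \emph{Lipschitz and bi-Lipschitz functions}, Rev. Mat. Iberoamericana \textbf{4} (1988), 115--121.

\bibitem{Luisto} R. Luisto, \emph{A characterization of BLD-mappings between metric spaces}, J. Geom. Anal. \textbf{27} (2017), 2081--2097.

\bibitem{Maleva} O. Maleva, \emph{Lipschitz quotient mappings with good ratio of constants}, Mathematika \textbf{49} (2002), 159--165.

\bibitem{MV} O. Martio and J. V\"ais\"al\"a, \emph{Elliptic equations and maps of bounded length distortion}, Math. Ann. \textbf{282} (1988), 423--443.

\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

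\bibitem{Walsh} J. J. Walsh, \emph{Light open and open mappings on manifolds. II}, Trans. Amer. Math. Soc. \textbf{217} (1976), 271--284.

\bibitem{Wilson} D. C. Wilson, \emph{Open mappings on manifolds and a counterexample to the Whyburn conjecture}, Duke Math. J. \textbf{40} (1973), 705--716.

\end{thebibliography}

\end{document}
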